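\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{$q$-Series multisums for every Dynkin diagram, quantum Weyl groups, and the C\'ordova--Shao identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $q$-series identities conjectured by C\'ordova and Shao, together with their extension to all simply-laced types. They express the principal character of the level $k$ vacuum module of an affine Lie algebra, for $k$ prime to the Coxeter number, as the trace of a product of quantum dilogarithms. More generally, we evaluate this trace, with all flavour variables, for every simple Lie algebra and every positive braid word. The non-simply-laced cases give further infinite families of sum-to-product identities. One member is a quadruple sum for the product in Nandi's third identity.
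\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\fg$ be a simple Lie algebra of rank $\ell$ and Coxeter number $h$. Let $A=((\alpha_i,\alpha_j))$ be its symmetrized Cartan matrix, with diagonal entries $2d_i$. The multisum
\begin{equation}\label{eq:ps}
\sum_{\nn\in(\ZZ_{\ge0})^\ell}\frac{q^{\nn^TA\nn/2}}{(q^{d_1};q^{d_1})_{n_1}\cdots(q^{d_\ell};q^{d_\ell})_{n_\ell}}
\end{equation}
is the graded dimension of the principal subspace of a basic module for a simply-laced or twisted affine Lie algebra. Baker, Kanade, Russell and Sadowski \cite{BKRS} observed that inverting $A$ turns these sums into sum sides of Rogers--Ramanujan-type identities. From $\mathrm G_2$ they obtained Capparelli's identity and the mod $9$ conjectures of Kanade and Russell. From $\mathrm F_4$ they obtained new mod $10$ identities and a positive quadruple sum for the first of Nandi's identities \cite{TT}. The mod $9$ conjectures have since been proved by Mizuno \cite{Miz} and Xia \cite{Xia}, and the modularity of principal subspace sums has been studied by Milas \cite{Mil}.

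These results belong to a programme begun by Lepowsky and Wilson \cite{LW}. The principal character of a standard module is an infinite product, and one wants a multisum for it that can be read off from the Dynkin diagram. Matrix inversion reaches $\mathrm A_2^{(2)}$ and $\mathrm D_4^{(3)}$ only at a few small levels. Bailey-type methods reach unbounded levels, but they depend heavily on the type; see, for example, \cite{War}.

Our starting point is a different manipulation of \eqref{eq:ps}: square the denominator and replace $q$ by $q^{-1}$. For $\mathrm F_4$ this leads to
\begin{equation}\label{eq:nandi}
\sum_{i,j,k,l\ge0}\frac{q^{ij+2jk+2kl+i+j+2k+2l}}{(q;q)_i^2\,(q;q)_j^2\,(q^2;q^2)_k^2\,(q^2;q^2)_l^2}
=\frac{(q^2,q^5,q^6,q^8,q^9,q^{12};q^{14})_\infty^{-1}}{(q;q)_\infty^2\,(q^2;q^2)_\infty^2}.
\end{equation}
The mod $14$ product here is the one in Nandi's third identity.

Sums of this kind can be attached to quivers. One forms an ordered product $S=\sum_\gamma S_\gamma X_\gamma$ of quantum dilogarithms in a quantum torus, called the spectrum generator or Donaldson--Thomas series. The \emph{trace of the monodromy} is then $\sum_\gamma S_\gamma^2$. Building on work of Cecotti, Neitzke and Vafa \cite{CNV}, C\'ordova and Shao \cite{CS} proposed that this trace computes the Schur index of a four-dimensional field theory. For the product quiver $\mathrm A_{n-1}\boxtimes\mathrm A_{k-1}$ with $\gcd(n,k)=1$, they conjectured that it is a power of $(q;q)_\infty$ times the vacuum character of the $W_n$ minimal model $(n,n+k)$. That character is the principal character of the level $k$ vacuum module of $\mathrm A_{n-1}^{(1)}$. The predictions for other types are developed in \cite{CSVY,CGS,SXY}. Cases in which the quiver is itself a Dynkin diagram of type $\mathrm A$ or $\mathrm D$ have been treated by $q$-hypergeometric methods, notably by Jennings-Shaffer and Milas \cite{JM} and in work of Kanade, Milas and Russell on double-pole identities. To our knowledge the general case was open. We prove it, and we do not require $\fg$ to be simply laced.

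\begin{thm}\label{thm:product}
Let $k\ge1$ be prime to $h$ and put $m=h+k$. Let $S$ be the series \eqref{eq:S} for the word $(1,2,\dots,\ell)$ repeated $k$ times. Then $\sum_\gamma S_\gamma^2$ converges as a formal series, and
\begin{equation}\label{eq:product}
\sum_\gamma S_\gamma^2=\prod_{i=1}^{\ell}\frac{(q^{md_i};q^{md_i})_\infty}{(q^{d_i};q^{d_i})_\infty^{k}}\ \prod_{\alpha>0}\theta\bigl(q^{(\rho,\alpha)};q^{md_\alpha}\bigr).
\end{equation}
In particular, in types $\mathrm A$, $\mathrm D$, $\mathrm E$ the principal character of the level $k$ vacuum module is
\begin{equation}\label{eq:CS}
\chi(\Omega(k\Lambda_0))=(q;q)_\infty^{\ell(k-1)}\sum_\gamma S_\gamma^2 .
\end{equation}
\end{thm}

This is a consequence of Theorem \ref{thm:main}, our main result, which treats an arbitrary word and includes the flavour variables. It identifies the trace of the monodromy with a Gaussian average of traces of the corresponding braid on finite-dimensional modules of the quantum group. Section \ref{sec:warm} states it, and Section \ref{sec:cox} deduces \eqref{eq:nandi} and \eqref{eq:product}.

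The proof, in Section \ref{sec:proof}, has three steps. We first write $S_\gamma$ as a matrix coefficient on the half $\cH$ of the quantum group, so that $\sum S_\gamma^2$ is computed by transfer operators on $\cH\otimes\cH$. We next prove a Plancherel formula that resolves $\cH\otimes\cH$ into finite-dimensional modules. Finally, a rank one calculation shows that the transfer operators act on these modules as Lusztig's braid group generators. The appendices identify \eqref{eq:S} with the usual spectrum generator and show that, in the simply-laced case, the trace is unchanged by mutation of the quiver.

\section{Notation and preliminaries}

\subsection{$q$-Series}
We put $q=v^2$, $(a;q)_n=\prod_{0\le t<n}(1-aq^t)$, $(q)_n=(q;q)_n$ and $\theta(a;q)=(a;q)_\infty(q/a;q)_\infty$. The quantum dilogarithm is
\[
\EE(z)=\sum_{n\ge0}\frac{(-v)^nz^n}{(q)_n}=\frac1{(-vz;q)_\infty}.
\]
If $XY=qYX$, we have the standard identities
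\begin{equation}\label{eq:dilog}
\EE(X+Y)=\EE(Y)\EE(X),\qquad \EE(X)\EE(Y)=\EE(Y)\,\EE(v^{-1}XY)\,\EE(X).
\end{equation}
We also use Euler's identity $\sum_t v^{t^2}z^t/(q)_t=(-vz;q)_\infty$ and
\begin{equation}\label{eq:rank}
\sum_{t}(-1)^tq^{\binom t2}\frac{(q)_p\,(q)_{p'}}{(q)_{p-t}(q)_{p'-t}(q)_t}=q^{pp'},
\end{equation}
which counts $p\times p'$ matrices over a finite field by rank.

Our ground field is $\KK=\mathbb R((v^{1/D}))$ for a sufficiently divisible $D$. Convergence always refers to the $v$-adic absolute value $|\cdot|$. We order $\KK$ by the sign of the lowest coefficient. A positive definite symmetric form over $\KK$ gives an ultrametric norm $\|x\|=|(x,x)|^{1/2}$ with $|(x,y)|\le\|x\|\,\|y\|$. The norm of an orthogonal sum is the largest of the norms of its terms.

\subsection{Root systems and principal characters}
Let $P\supset Q$ be the weight and root lattices of $\fg$, let $P^+$ be the set of dominant weights, $W$ the Weyl group and $\rho$ the Weyl vector. Short roots have $(\alpha,\alpha)=2$, and $d_\alpha=(\alpha,\alpha)/2$. For a weight $\nu$ we write $\nu^2=(\nu,\nu)$ and $\nu_i=\langle\nu,\alpha_i^\vee\rangle$. We set $v_i=v^{d_i}$, $q_i=v_i^2$, and write $\EE_i$ for $\EE$ with $v$ replaced by $v_i$.

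Let $\widehat W=W\ltimes hQ$, acting on $P$, with sign character $\varepsilon$. Macdonald's identity \cite{Mac}, for the untwisted affine root system if $\fg$ is simply laced and for the twisted one otherwise, specializes to
\begin{equation}\label{eq:mac}
\sum_{w\in\widehat W}\varepsilon(w)\,q^{\frac m{2h}((w\rho)^2-\rho^2)+(\rho-w\rho,\rho)}
=\prod_{i}(q_i^m;q_i^m)_\infty\prod_{\alpha>0}\theta\bigl(q^{(\rho,\alpha)};q^{md_\alpha}\bigr).
\end{equation}
For simply-laced $\fg$ and $m=h+k$, Lepowsky's numerator formula says that \eqref{eq:mac} divided by $(q)_\infty^\ell$ is $\chi(\Omega(k\Lambda_0))$. If moreover $\gcd(k,h)=1$, this is the normalized vacuum character of the simple principal $W$-algebra of $\fg$ at level $-h+h/m$; see \cite{KW}.

For $\lambda\in P^+$ define
\begin{equation}\label{eq:M}
M_\lambda=\sum_{w\in W}\varepsilon(w)\,q^{(\lambda+\rho-w\rho)^2/2}=q^{\lambda^2/2}\prod_{\alpha>0}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr).
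\end{equation}
By Weyl's character formula, $M_\lambda$ is the coefficient of the irreducible character $\chi_\lambda$ in $\sum_{\mu\in P}q^{\mu^2/2}e^\mu$.

\subsection{Quantum group background}\label{sec:qg}
The facts recalled here are in \cite{Kas,Lus}. We write $[n]=(v_i^n-v_i^{-n})/(v_i-v_i^{-1})$ and $x^{(n)}=x^n/[n]!$, where $i$ is clear from the context.

Let $V_\lambda=\bigoplus_\nu V_\lambda[\nu]$ be the irreducible $U_v(\fg)$-module of highest weight $\lambda\in P^+$. It has a positive definite form for which weight spaces are orthogonal, and for $x$ of weight $\nu$,
\begin{equation}\label{eq:EF}
(E_iF_j-F_jE_i)x=\delta_{ij}[\nu_i]\,x,\qquad (F_ix,y)=v_i^{\nu_i-1}(x,E_iy).
\end{equation}
For each $i$, the module is an orthogonal sum of strings $x,F_ix,\dots,F_i^{(n)}x$ with $E_ix=0$, and the vectors of a string have equal norms. Hence $E_i$ and $F_i$ have operator norm at most $|v|^{-C\sqrt{\lambda^2}}$, with $C$ independent of $\lambda$.

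Lusztig's operator $T_i=T'_{i,1}$ is given on a string by
\begin{equation}\label{eq:T}
T_iF_i^{(j)}x=(-1)^jv_i^{j(n-j+1)}F_i^{(n-j)}x .
\end{equation}
On vectors of weight $\nu$ it follows that
\begin{equation}\label{eq:Trel}
T_iF_i=-v_i^{\nu_i}E_iT_i,\qquad T_iE_i=-v_i^{-\nu_i-2}F_iT_i,
\end{equation}
and, by the $q$-Vandermonde sum,
\begin{equation}\label{eq:Tsum}
T_i=\sum_{r-s=\nu_i}(-v_i)^sF_i^{(r)}E_i^{(s)} .
\end{equation}
The $T_i$ satisfy the braid relations and preserve the $\ZZ[v^{\pm1}]$-form of $V_\lambda$. At $v=1$ they become lifts $\dot s_i$ of the simple reflections to the simply connected group. If $w_0$ is the longest element, then
\begin{equation}\label{eq:twist}
T_{w_0}^2=\pm\, q^{((\lambda+\rho)^2-\rho^2-\nu^2)/2}\qquad\text{on }V_\lambda[\nu].
\end{equation}
Indeed, for $\nu=\lambda$ this follows from \eqref{eq:T}. Also, $T_{w_0s_i}$ conjugates $E_i,F_i$ to $E_{i^*},F_{i^*}$, where $\alpha_{i^*}=-w_0\alpha_i$. So \eqref{eq:Trel} gives $T_{w_0}^2F_i=v_i^{2\nu_i-2}F_iT_{w_0}^2$ on weight $\nu$, and \eqref{eq:twist} follows by induction.

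Finally, let $\cH$ be Lusztig's algebra $\mathbf f$ over $\KK$. It has generators $\vartheta_i$ of degree $\alpha_i$ and a positive definite graded form with $(1,1)=1$ (see \cite[Ch.\ 1, 14, 16]{Lus}, with $v$ and $v^{-1}$ exchanged). Let $f_i$ be left multiplication by $\vartheta_i$, and let $e_i$ be its adjoint. Then $e_i1=0$ and
\begin{equation}\label{eq:boson}
e_if_j^{(p)}=v^{-p(\alpha_i,\alpha_j)}f_j^{(p)}e_i+\delta_{ij}\frac{v_i^{1-p}}{1-q_i}f_i^{(p-1)} .
\end{equation}
For each $i$ there is an orthogonal decomposition
\begin{equation}\label{eq:string}
\cH=\bigoplus_{p\ge0}f_i^{(p)}\ker e_i,\qquad (f_i^{(p)}x,f_i^{(p)}y)=\frac{(x,y)}{(q_i)_p}\quad(x,y\in\ker e_i).
\end{equation}

\section{The multisums, and warmups}\label{sec:warm}

\subsection{The multisums}
Fix a word $\ii=(i_1,\dots,i_N)$ in which each of the letters $1,\dots,\ell$ occurs. On $\ZZ^N$, with basis $\epsilon_1,\dots,\epsilon_N$, define a skew form and a quantum torus by
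\[
\omega(\epsilon_a,\epsilon_b)=\tfrac12(\alpha_{i_a},\alpha_{i_b})\quad(a<b),\qquad X_\gamma X_{\gamma'}=v^{\omega(\gamma,\gamma')}X_{\gamma+\gamma'} .
\]
Let $\Gamma=\{\nn\in\ZZ^N\mid\sum_an_a\alpha_{i_a}=0\}$. A \emph{chord} is a pair $a<b$ with $i_a=i_b$. For a chord we put $\gamma_{ab}=\epsilon_b-\epsilon_a\in\Gamma$ and $X_{ab}=X_{\gamma_{ab}}$.

The chords joining consecutive occurrences of a letter form a basis of $\Gamma$. Among basis vectors, $\omega(\gamma_{ab},\gamma_{bc})=d_{i_b}$, and $\omega(\gamma_{ab},\gamma_{cd})=(\alpha_{i_a},\alpha_{i_c})$ if $a<c<b<d$. Nested or disjoint chords pair to zero. This is the usual (valued) quiver of a word. For $(1,\dots,\ell)^k$ it is the triangle product of the Dynkin diagram of $\fg$ with $\mathrm A_{k-1}$.

Define
\begin{equation}\label{eq:S}
S=\sum_{\gamma\in\Gamma}S_\gamma X_\gamma=\prod_{\text{chords }(a,b)}\EE_{i_a}(X_{ab}),
\end{equation}
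with the factors in decreasing lexicographic order of $(a,b)$ from left to right. This is the spectrum generator of the quiver; see Appendix \ref{app:green}. Each coefficient is a finite sum:
\begin{equation}\label{eq:Sgamma}
S_\gamma=\sum_{\sum n_{ab}\gamma_{ab}=\gamma}v^{\sum_{(a,b)>(c,d)}\omega(\gamma_{ab},\gamma_{cd})n_{ab}n_{cd}}\prod_{(a,b)}\frac{(-v_{i_a})^{n_{ab}}}{(q_{i_a})_{n_{ab}}}.
\end{equation}

The monodromy is $S\overline S$, where $\overline S=\sum S_\gamma X_{-\gamma}$. Its flavoured trace records the coefficients of the $X_\phi$ with $\phi$ in the radical of $\omega|_\Gamma$. To describe this radical, note that for $\phi\in\Gamma$,
\[
\omega(\epsilon_a,\phi)=d_{i_a}\Bigl(\phi_a+\Bigl\langle\sum_{b>a}\phi_b\alpha_{i_b},\alpha_{i_a}^\vee\Bigr\rangle\Bigr).
\]
So $\phi$ is in the radical exactly when this equals $(\mu,\alpha_{i_a})$ for some $\mu\in P$ and all $a$, that is, when
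\begin{equation}\label{eq:phi}
\phi_a=\langle s_{i_{a+1}}\cdots s_{i_N}\mu,\alpha_{i_a}^\vee\rangle .
\end{equation}
The vector $\phi(\mu)$ defined by \eqref{eq:phi} lies in $\Gamma$ exactly when $s_{i_1}\cdots s_{i_N}\mu=\mu$. For such $\mu$, the coefficient of $X_{\phi(\mu)}$ in $S\overline S$ is
\[
Z_\ii(\mu)=\sum_{\gamma\in\Gamma}S_{\gamma+\phi(\mu)}S_\gamma .
\]

\begin{thm}\label{thm:main}
The coefficients $S_\gamma$ tend to $0$. For every $\mu\in P$ fixed by $s_{i_1}\cdots s_{i_N}$,
\begin{equation}\label{eq:main}
Z_\ii(\mu)\prod_{a=1}^N(q_{i_a})_\infty=q^{-\mu^2/2}\sum_{\lambda\in P^+}M_\lambda\,\tr\bigl(T_{i_1}\cdots T_{i_N}\mid V_\lambda[\mu]\bigr).
\end{equation}
In particular, $Z_\ii(0)$ depends only on the conjugacy class of the braid $\ii$.
\end{thm}

\subsection{Identities from $\mathrm A_1$}
For $\ii=(1,\dots,1)$, repeated use of \eqref{eq:dilog} gives $S=\EE(X_{12})\EE(X_{23})\cdots\EE(X_{N-1,N})$. By \eqref{eq:T}, $T_1$ acts on $V_{j\alpha_1}[0]$ as $(-1)^jq^{j(j+1)/2}$. Thus \eqref{eq:main} becomes the known identity
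\[
\sum_{n_1,\dots,n_{N-1}\ge0}\frac{q^{\sum n_a+\sum n_an_{a+1}}}{(q)_{n_1}^2\cdots(q)_{n_{N-1}}^2}
=\frac1{(q)_\infty^N}\sum_{j\ge0}(-1)^{Nj}q^{j^2+Nj(j+1)/2}(1-q^{2j+1});
\]
compare \cite{JM}. For odd $N$ the right side involves an Andrews--Gordon product, and for even $N$ a false theta function.

\subsection{Sums from a Cartan matrix}
For $\ii=(1,\dots,\ell,1,\dots,\ell)$ there is one chord for each letter, and \eqref{eq:Sgamma} gives
\[
Z_\ii(0)=\sum_{\nn\in(\ZZ_{\ge0})^\ell}\frac{q^{\sum_id_in_i-\sum_{i<j}(\alpha_i,\alpha_j)n_in_j}}{\prod_i(q_i)_{n_i}^2}
=\sum_{\nn\in(\ZZ_{\ge0})^\ell}\frac{q^{-\nn^TA\nn/2}}{\prod_i(q_i^{-1};q_i^{-1})_{n_i}^2}.
\]
This is the manipulation of \eqref{eq:ps} described in the introduction.

\section{Identities from Coxeter words}\label{sec:cox}

In this section we deduce our identities from Theorem \ref{thm:main}. Let $c=s_1\cdots s_\ell$ and $\dot c=\dot s_1\cdots\dot s_\ell$, and let $L_\lambda$ be the irreducible $\fg$-module of highest weight $\lambda$.

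\subsection{Arbitrary level}

\begin{thm}\label{thm:cox}
Let $k\ge1$, $m=h+k$ and $\ii=(1,\dots,\ell)^k$. If $c^k\mu=\mu$, then
\[
Z_\ii(\mu)\prod_{i}(q_i)_\infty^k=\sum_{\lambda\in P^+}\tr\bigl(\dot c^{\,k}\mid L_\lambda[\mu]\bigr)\,
q^{\frac m{2h}((\lambda+\rho)^2-\rho^2-\mu^2)-(\lambda,\rho)}\prod_{\alpha>0}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr).
\]
\end{thm}

\begin{proof}
In the braid group we have $(T_1\cdots T_\ell)^h=T_{w_0}^2$ \cite{BS}. By \eqref{eq:twist}, the operator
\[
q^{-\frac k{2h}((\lambda+\rho)^2-\rho^2-\mu^2)}(T_1\cdots T_\ell)^k
\]
has finite order on $V_\lambda[\mu]$. Its trace is therefore a constant. The trace is also a Laurent polynomial in $v^{1/D}$, so we may compute it at $v=1$. Now substitute in \eqref{eq:main}.
\end{proof}

Expressions of this shape were proposed for Schur indices, on physical grounds, in \cite{BN,SXY}.

\subsection{Level prime to $h$}

\begin{proof}[Proof of Theorem \ref{thm:product}]
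As $c$ is a power of $c^k$, the element $c^k$ fixes no nonzero weight. Hence $\tr(\dot c^{\,k}\mid L_\lambda[0])=\chi_\lambda(\dot c^{\,k})$, and only $\lambda\in Q$ contribute.

We evaluate this character following Kostant \cite{Kos2}. In the adjoint group, $\dot c$ is conjugate to $\exp(2\pi\sqrt{-1}\rho^\vee/h)$ \cite{Kos1}. So $\chi_\lambda(\dot c^{\,k})=J(\lambda+\rho)/J(\rho)$, where
\[
J(\nu)=\sum_{w\in W}\varepsilon(w)\exp\bigl(2\pi\sqrt{-1}\,k\langle w\nu,\rho^\vee\rangle/h\bigr).
\]
Here $J(\rho)\neq0$, because positive roots have heights between $1$ and $h-1$. The function $J$ is anti-invariant under $\widehat W$, and $\rho$ is the only weight in the open fundamental alcove of $\widehat W$. Therefore the character equals $\varepsilon(w)$ if $\lambda+\rho=w\rho$ with $w\in\widehat W$, and it vanishes otherwise.

By Weyl's denominator formula,
\[
q^{-(\lambda,\rho)}\prod_{\alpha>0}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr)=\sum_{u\in W}\varepsilon(u)\,q^{(\rho-u(\lambda+\rho),\rho)}.
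\]
So the sum in Theorem \ref{thm:cox} with $\mu=0$ is the left side of \eqref{eq:mac}. This proves \eqref{eq:product} and \eqref{eq:CS}.
\end{proof}

\subsection{Nandi's third product}
Take $\fg$ of type $\mathrm B_2$, with $d_1=1$, $d_2=2$ and $h=4$, and let $\ii=(1,2,1,1,2,2)$. The element $X_{34}$ commutes with $X_{25}$ and $X_{26}$, so \eqref{eq:dilog} gives
\begin{align*}
S&=\EE_2(X_{56})\EE_2(X_{26})\EE_2(X_{25})\cdot\EE_1(X_{34})\EE_1(X_{14})\EE_1(X_{13})\\
&=\EE_2(X_{25})\EE_2(X_{56})\EE_1(X_{13})\EE_1(X_{34}).
\end{align*}
The nonzero pairings are $\omega(\gamma_{25},\gamma_{56})=\omega(\gamma_{25},\gamma_{13})=2$ and $\omega(\gamma_{13},\gamma_{34})=1$. Hence $Z_\ii(0)$ is the left side of \eqref{eq:nandi}.

A cyclic shift turns $\ii$ into $(2,1,2,1,1,2)$, which is the same braid as $(1,2)^3$. Theorems \ref{thm:product} and \ref{thm:main} now give
\[
Z_\ii(0)=\frac{(q^7;q^7)_\infty(q^{14};q^{14})_\infty\,\theta(q;q^7)\theta(q^3;q^7)\theta(q^2;q^{14})\theta(q^4;q^{14})}{(q;q)_\infty^3(q^2;q^2)_\infty^3},
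\]
and this is the right side of \eqref{eq:nandi}.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The coefficients $S_\gamma$ as matrix coefficients}
For $n\in\ZZ$ define an operator of degree $n\alpha_i$ on $\cH$ by
\[
H_i^{[n]}=\sum_{r-s=n}(-v_i)^sv_i^{-rs}f_i^{(r)}e_i^{(s)} .
\]
Only finitely many terms act nontrivially on any given vector. We claim that for $x\in\ker e_i$,
\begin{equation}\label{eq:H}
H_i^{[n]}f_i^{(p)}x=\frac{(-v_i)^pv_i^{p(p+n)}}{(q_i)_p}f_i^{(p+n)}x ,
\end{equation}
where negative divided powers are zero. Drop the index $i$. By \eqref{eq:boson},
\[
e^{(s)}f^{(s+t)}x=\frac{v^{-st}}{(q)_s}f^{(t)}x,\qquad\text{and}\qquad f^{(r)}f^{(t)}=v^{-rt}\frac{(q)_{r+t}}{(q)_r(q)_t}f^{(r+t)}.
\]
With $p=s+t$ and $p'=r+t$ we have $-rs-st-rt=t^2-pp'$. So \eqref{eq:H} reduces to \eqref{eq:rank}.

\begin{prop}\label{prop:wick}
For $\nn\in\Gamma$ we have $S_\nn=\bigl(1,H_{i_1}^{[n_1]}\cdots H_{i_N}^{[n_N]}1\bigr)$. For $\nn\notin\Gamma$ the right side is zero.
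\end{prop}

\begin{proof}
The second statement is clear from the grading. Put $y_a=X_{\epsilon_a}$ and $Y_a(n)=v_{i_a}^{n^2/2}y_a^n$. Then $y_by_a=v^{-(\alpha_{i_a},\alpha_{i_b})}y_ay_b$ for $a<b$, and $Y_1(n_1)\cdots Y_N(n_N)=X_\nn$ for $\nn\in\Gamma$. Consider the following series with coefficients in $\cH$:
\begin{align*}
\Phi_a&=\sum_{n_a,\dots,n_N\in\ZZ}\bigl(H_{i_a}^{[n_a]}\cdots H_{i_N}^{[n_N]}1\bigr)\,Y_a(n_a)\cdots Y_N(n_N),\\
\Psi_a&=\sum_{n_a,\dots,n_N\ge0}\bigl(f_{i_a}^{(n_a)}\cdots f_{i_N}^{(n_N)}1\bigr)\,Y_a(n_a)\cdots Y_N(n_N).
\end{align*}
All series in this proof are supported in the cone where every $n_b+\dots+n_N\ge0$, so their products are defined. Let $S^{(a)}$ be the part of the product \eqref{eq:S} over chords with left end at least $a$. We show by descending induction that $\Phi_a=S^{(a)}\Psi_a$. For $a=N+1$ all three series equal $1$.

Let $i=i_a$, and let $y$ be the sum of the $y_b$ with $b>a$ and $i_b=i$. From \eqref{eq:boson}, the commutation rule for the $y_b$, and $Y_b(n+1)=v_i^{n+1/2}y_bY_b(n)$, we get
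\[
e_i\Psi_{a+1}=\frac{v_i^{1/2}}{1-q_i}\,y\,\Psi_{a+1},\qquad\text{hence}\qquad e_i^{(s)}\Psi_{a+1}=\frac{v_i^{s^2/2}}{(q_i)_s}\,y^s\,\Psi_{a+1}.
\]
This is a form of Feigin's homomorphism \cite{Ber}. Now $y_a$ commutes with $S^{(a+1)}$, and $y_ay=q_i\,yy_a$. Therefore
\begin{align*}
\Phi_a&=S^{(a+1)}\sum_{r,s\ge0}\frac{(-v_i)^s\,v_i^{-rs+(r-s)^2/2+s^2/2}}{(q_i)_s}\,y_a^{r-s}y^s\,f_i^{(r)}\Psi_{a+1}\\
&=S^{(a+1)}\sum_{s\ge0}\frac{(-v_i)^s\,v_i^{s^2}y_a^{-s}y^s}{(q_i)_s}\ \sum_{r\ge0}Y_a(r)f_i^{(r)}\Psi_{a+1}
=S^{(a+1)}\,\EE_i(v_iy_a^{-1}y)\,\Psi_a .
\end{align*}
We have $v_iy_a^{-1}y=\sum_bX_{ab}$, and $X_{ab}X_{ac}=q_iX_{ac}X_{ab}$ for $b<c$. So the first identity in \eqref{eq:dilog} completes the induction. The proposition is the coefficient of $1\in\cH$ in $\Phi_1=S\Psi_1$.
\end{proof}

\subsection{A Plancherel formula}
For $\mu\in P$ let $\cF_\mu=\cH\otimes\cH$, with the product form, and let $\xi_\mu=1\otimes1$. If $x$ and $y$ have degrees $\beta$ and $\beta'$, we give $x\otimes y$ the weight $\mu-\beta+\beta'$. On vectors of weight $\nu$ define
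\begin{equation}\label{eq:action}
F_i=f_i\otimes1+v_i^{\nu_i-1}(1\otimes e_i),\qquad E_i=1\otimes f_i+v_i^{-\nu_i-1}(e_i\otimes1).
\end{equation}
A direct check with \eqref{eq:boson} shows that both relations \eqref{eq:EF} hold on $\cF_\mu$. By induction on the total degree, $\cF_\mu$ is spanned by the vectors $u\xi_\mu$, where $u$ runs over monomials in the $E_i$ and $F_i$.

The space $\cF_\mu$ is a model for Lusztig's $\dot{\mathbf U}1_\mu$ with its inner product \cite[Ch.\ 26]{Lus}. Gaussian functionals similar to the one below occur in the work of Habiro and L\^e \cite{HL}.

\begin{prop}\label{prop:planch}
For every monomial $u$ of weight zero in the $E_i$ and $F_i$,
\begin{equation}\label{eq:planch}
q^{\mu^2/2}(\xi_\mu,u\xi_\mu)=\sum_{\lambda\in P^+}M_\lambda\tr(u\mid V_\lambda[\mu]).
\end{equation}
\end{prop}

\begin{proof}
The right side converges, by \eqref{eq:M} and the bound on the norms of $E_i$ and $F_i$. It tends to $0$ as $\mu^2\to\infty$, since only $\lambda$ with $\lambda^2\ge\mu^2$ contribute. The left side also tends to $0$, since $(\xi_\mu,u\xi_\mu)$ is a Laurent polynomial in the $v_i^{\mu_i}$. Let $D_\mu(u)$ be the difference of the two sides. We first show that
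\begin{equation}\label{eq:cyc}
D_\mu(uF_i)=D_{\mu-\alpha_i}(F_iu)
\end{equation}
for $u$ of weight $\alpha_i$. For the right side of \eqref{eq:planch} this is cyclicity of the trace.

For the left side, let $r_i$ be right multiplication by $\vartheta_i$ on $\cH$, with adjoint $r_i^*$. We have $[f_j,r_i]=[e_j,r_i^*]=0$. By \eqref{eq:boson}, both $[e_j,r_i]$ and $[r_i^*,f_j]$ act in degree $\beta$ as the scalar $\delta_{ij}v^{-(\alpha_i,\beta)}/(1-q_i)$. It follows that the weight-preserving map
\[
R=r_i\otimes1+v_i^{1-\mu_i}(1\otimes r_i^*)\colon\ \cF_{\mu-\alpha_i}\to\cF_\mu
\]
commutes with all $E_j$ and $F_j$. It sends $\xi_{\mu-\alpha_i}$ to $F_i\xi_\mu$. Hence, with $\eta=u\xi_{\mu-\alpha_i}$,
\[
(\xi_\mu,uF_i\xi_\mu)=(\xi_\mu,R\eta)=v_i^{1-\mu_i}(1\otimes\vartheta_i,\eta)=v_i^{2-2\mu_i}(\xi_{\mu-\alpha_i},F_i\eta).
\]
As $q^{\mu^2/2}v_i^{2-2\mu_i}=q^{(\mu-\alpha_i)^2/2}$, this proves \eqref{eq:cyc}.

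We now induct on the length of $u$. We have $D_\mu(1)=0$ by the remark after \eqref{eq:M}. For $u\ne1$, let $\mathbf E$ and $\mathbf F$ be the subwords of $u$ formed by the $E_i$ and by the $F_i$, and let $\beta\neq0$ be the weight of $\mathbf E$. By \eqref{eq:EF} and the induction hypothesis, moving an $E_i$ past an $F_j$ does not change $D_\mu$. Together with \eqref{eq:cyc}, this gives
\[
D_\mu(u)=D_\mu(\mathbf{EF})=D_{\mu-\beta}(\mathbf{FE})=D_{\mu-\beta}(u).
\]
Thus $D_\mu(u)=\lim_{n\to\infty}D_{\mu-n\beta}(u)=0$.
\end{proof}

Choose an orthogonal basis $B_\lambda$ of each $V_\lambda[\mu]$. Adjoints of monomials are given by the same rule \eqref{eq:EF} on $\cF_\mu$ and on $V_\lambda$. So for all linear combinations $u,u'$ of monomials,
\[
(u\xi_\mu,u'\xi_\mu)=q^{-\mu^2/2}\sum_\lambda M_\lambda\sum_{x\in B_\lambda}\frac{(ux,u'x)}{(x,x)}.
\]
For $u=u'$ every term is nonnegative. Consequently $\pi_x(u\xi_\mu)=ux$ is a well-defined bounded map $\cF_\mu\to V_\lambda$, and it commutes with all $E_i$ and $F_i$. Together the $\pi_x$ embed $\cF_\mu$ isometrically into a completed orthogonal sum. This embedding extends to the completion $\widehat\cF_\mu$, and so
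\begin{equation}\label{eq:parseval}
(\xi_\mu,\eta)=q^{-\mu^2/2}\sum_\lambda M_\lambda\sum_{x\in B_\lambda}\frac{(x,\pi_x\eta)}{(x,x)}\qquad(\eta\in\widehat\cF_\mu).
\end{equation}

\subsection{The transfer operators}
On the weight space $\widehat\cF_\mu[\nu]$ define
\begin{equation}\label{eq:cT}
\cT_i=(q_i)_\infty\sum_{n\in\ZZ}(-v_i)^n\,H_i^{[n+\nu_i]}\otimes H_i^{[n]} .
\end{equation}
Consider the summand $f_i^{(a)}\ker e_i\otimes f_i^{(b)}\ker e_i$. By \eqref{eq:string} and \eqref{eq:H}, the $n$th term of \eqref{eq:cT} kills it unless $a+n+\nu_i\ge0$ and $b+n\ge0$. In that case it has norm at most $|v_i|^{a+b+n}$ there. So the $n$th term has operator norm at most $|v_i|^{|n|-|\nu_i|}$, and \eqref{eq:cT} converges in norm to a bounded map $\widehat\cF_\mu[\nu]\to\widehat\cF_\mu[s_i\nu]$.

\begin{prop}\label{prop:braid}
For each of the maps $\pi=\pi_x$ we have $\pi\cT_i=T_i\pi$.
\end{prop}

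\begin{proof}
We drop the index $i$. Fix homogeneous $y,y'\in\ker e$, and put $\ket{a,b}=f^{(a)}y\otimes f^{(b)}y'$. By \eqref{eq:string} and continuity, it suffices to treat these vectors. In this proof ``weight'' means the pairing with $\alpha_i^\vee$. If $\ket{0,0}$ has weight $\kappa$, then $\ket{a,b}$ has weight $\nu=\kappa-2a+2b$, and
\begin{align}
(1-q)F\ket{a,b}&=v^{-a}(1-q^{a+1})\ket{a+1,b}+v^{\nu-b}\ket{a,b-1},\label{eq:Fab}\\
(1-q)E\ket{a,b}&=v^{-b}(1-q^{b+1})\ket{a,b+1}+v^{-\nu-a}\ket{a-1,b},\label{eq:Eab}\\
\cT\ket{a,b}&=\frac{(q)_\infty}{(q)_a(q)_b}\sum_{(a'-a)-(b'-b)=\nu}(-v)^{a+b'}v^{aa'+bb'}\ket{a',b'}.\label{eq:Tab}
\end{align}

\emph{Step 1: the vector $\ket{0,0}$.} We have $E^{(s)}\ket{0,0}=\ket{0,s}$. Induction on $r$, using \eqref{eq:Fab}, then gives
\[
F^{(r)}E^{(s)}\ket{0,0}=\sum_{t\ge0}\frac{v^{t^2+\sigma t}}{(q)_t}\ket{r-t,s-t},\qquad\sigma=\kappa+s-r .
\]
Fix $r-s$ and sum over $s$. By Euler's identity,
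\begin{equation}\label{eq:gen}
\sum_sz^sF^{(r)}E^{(s)}\pi\ket{0,0}=(-v^{\sigma+1}z;q)_\infty\sum_sz^s\,\pi\ket{r,s}.
\end{equation}
The left side is a polynomial in $z$, because $V_\lambda$ is finite-dimensional. If $\sigma\ge0$, the coefficients of $1/(-v^{\sigma+1}z;q)_\infty$ tend to $0$, and hence
\begin{equation}\label{eq:decay}
\pi\ket{r,s}\to0\qquad\text{as }s\to\infty\text{ with }r-s\text{ fixed}.
\end{equation}
Formulas \eqref{eq:Fab} and \eqref{eq:Eab} are exchanged by $a\leftrightarrow b$, $\kappa\mapsto-\kappa$, so \eqref{eq:decay} also holds for $\sigma<0$. Now take $\sigma=0$ and $z=-v$ in \eqref{eq:gen}. By \eqref{eq:Tsum} and \eqref{eq:Tab}, the result is $T\pi\ket{0,0}=\pi\cT\ket{0,0}$.

\emph{Step 2: $\cT$ satisfies \eqref{eq:Trel} coefficientwise.} Put
\[
K=\frac{(q)_\infty(-v)^{a+b'}v^{aa'+bb'}}{(1-q)(q)_a(q)_b},\qquad \Delta(p,p')=v^{p-p'}+v^{p'-p}-v^{-p-p'} .
\]
If $(a'-a)-(b'-b)=\nu-1$, the coefficients of $\ket{a',b'}$ in $\cT F\ket{a,b}$ and in $E\cT\ket{a,b}$ are, respectively,
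\begin{align*}
K\bigl(-v^{1+a'-a}+v^{\nu-b-b'}(1-q^b)\bigr)&=-v^\nu K\Delta(b,b'),\\
K\bigl(-v^{-b-b'}(1-q^{b'})+v^{\nu-1+a-a'}\bigr)&=K\Delta(b,b').
\end{align*}
If $(a'-a)-(b'-b)=\nu+1$, the coefficients in $\cT E\ket{a,b}$ and in $F\cT\ket{a,b}$ are, respectively,
\begin{align*}
K\bigl(v^{b'-b}-v^{-\nu-1-a-a'}(1-q^a)\bigr)&=v^{-\nu-1}K\Delta(a,a'),\\
K\bigl(v^{1-a-a'}(1-q^{a'})-v^{-\nu+b-b'}\bigr)&=-vK\Delta(a,a').
\end{align*}
Thus $\cT F=-v^\nu E\cT$ and $\cT E=-v^{-\nu-2}F\cT$ on $\ket{a,b}$, where $E$ and $F$ are applied termwise to \eqref{eq:Tab}.

\emph{Step 3: conclusion.} The operators $E$ and $F$ are unbounded, so we must justify applying $\pi$ to these identities. The coefficients in \eqref{eq:Tab} are $O(v^{b'})$. Hence applying $E$ or $F$ termwise produces two series with bounded coefficients. By \eqref{eq:decay}, both converge after $\pi$ is applied, so they may be regrouped as in Step 2. On $\ket{a,b}$ this gives
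\[
\pi\cT F=-v^\nu E\,\pi\cT,\qquad\pi\cT E=-v^{-\nu-2}F\,\pi\cT .
\]
By \eqref{eq:Trel}, the map $T\pi$ satisfies the same relations as $\pi\cT$. The two maps agree on $\ket{0,0}$, which generates the span of the $\ket{a,b}$ under $E$ and $F$. Hence they agree on that span.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\phi=\phi(\mu)$ and $\eta=\cT_{i_1}\cdots\cT_{i_N}\xi_\mu$. We compute $(\xi_\mu,\eta)$ in two ways.

The factor $\cT_{i_a}$ acts on the weight $s_{i_{a+1}}\cdots s_{i_N}\mu$, so the shift $\nu_i$ in \eqref{eq:cT} is $\phi_a$. Expanding the norm-convergent series and using Proposition \ref{prop:wick}, we obtain the convergent sum
\[
(\xi_\mu,\eta)=\prod_a(q_{i_a})_\infty\sum_{\nn\in\Gamma}S_{\nn+\phi}S_\nn\prod_a(-v_{i_a})^{n_a}.
\]
The last product is $1$ on $\Gamma$. So this is the left side of \eqref{eq:main}, and the case $\mu=0$ shows that $S_\gamma\to0$.

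On the other hand, $\pi_x\eta=T_{i_1}\cdots T_{i_N}x$ by Proposition \ref{prop:braid}. By \eqref{eq:parseval}, $(\xi_\mu,\eta)$ is therefore the right side of \eqref{eq:main}.
\end{proof}

\subsection{Concluding remarks}
Our identities differ from the Andrews--Gordon identities in two ways. They carry the Euler factors prescribed in \cite{CS}, and for a general word the finite sums \eqref{eq:Sgamma} contain signs. It would be interesting to remove both.

Theorem \ref{thm:product} concerns vacuum modules. Propositions \ref{prop:planch} and \ref{prop:braid} allow any weight zero element of the quantum group to be inserted in the trace. Central elements are the natural candidates for reaching the other standard modules of level $k$.

\appendix

\section{The maximal green sequence}\label{app:green}
We check that \eqref{eq:S} is the product of quantum dilogarithms along a maximal green sequence, which is how the spectrum generator is computed in \cite{CS,Kel}. Sequences of this kind are known; see \cite{SW}.

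Mutating a basis of $\Gamma$ at a vector $\gamma$ belonging to the letter $i$ replaces $\gamma$ by $-\gamma$, and each other basis vector $\delta$ by $\delta+\max(0,\omega(\gamma,\delta)/d_i)\gamma$. We claim that one can mutate at all chords in increasing lexicographic order, and that this ends at the negative of the initial basis.

Suppose that the chords with left end less than $a$ have been used. Let a letter occupy the positions $p_1<\dots<p_t$, of which exactly $j$ are less than $a$. Inductively, the basis vectors of this letter are the $-\gamma_{p_sp_{s+1}}$ for $s<j$, the $\gamma_{p_sp_{s+1}}$ for $s>j$, and, if $0<j<t$, the vector $-\gamma_{p_jp_t}$.

A chord $\gamma_{ab}$ pairs nonpositively with all such vectors of the other letters, so these do not change. For the letter $i_a$ we have $a=p_{j+1}$, and we mutate at $\gamma_{ap_s}$ for $s=j+2,\dots,t$ in turn. The only positive pairings equal $d_{i_a}$. They produce the changes
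\begin{align*}
-\gamma_{ap_{s-1}}&\mapsto\gamma_{p_{s-1}p_s}&&(s>j+2),\\
\gamma_{p_sp_{s+1}}&\mapsto\gamma_{ap_{s+1}}&&(s<t),\\
-\gamma_{p_jp_t}&\mapsto-\gamma_{p_ja}&&(s=t,\ j>0).
\end{align*}
The resulting basis has the stated form with $a+1$ in place of $a$, which proves the claim.

\section{Change of quiver}
Let $\fg$ be simply laced. Mutation of the quiver at a basis vector $\gamma$ changes the Donaldson--Thomas series by the following rule \cite{KS,Kel}. One has
\begin{equation}\label{eq:mut}
S=S'\,\EE(X_\gamma)=\EE(X_\gamma)\,S'',\qquad \widetilde S=\EE(X_{-\gamma})\,S' ,
\end{equation}
where $\widetilde S$ is the new series, and $S'$ and $S''$ have finite support on each line $\delta+\ZZ\gamma$. (They count representations that do not have the simple representation at $\gamma$ as a subobject, or as a quotient.) Formally, invariance of the trace is just cyclicity. The next proposition supplies the convergence.

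\begin{prop}
Assume \eqref{eq:mut} and $S_\delta\to0$. Then $\widetilde S_\delta\to0$, and $\sum_\delta\widetilde S_{\delta+\phi}\widetilde S_\delta=\sum_\delta S_{\delta+\phi}S_\delta$ for every $\phi$ in the radical of $\omega|_\Gamma$.
\end{prop}

\begin{proof}
Put $e=\omega(\gamma,\delta)$ and $g_\delta(z)=\sum_nS_{\delta+n\gamma}z^n$, and define $\widetilde g_\delta$ similarly. By \eqref{eq:mut} there are Laurent polynomials $p',p''$ with
\[
g_\delta=\frac{p'}{(-v^{1-e}z;q)_\infty}=\frac{p''}{(-v^{1+e}z;q)_\infty},\qquad\widetilde g_\delta=\frac{p'}{(-v^{1-e}/z;q)_\infty}.
\]
If $e>0$, then $p'=p''\,(-v^{1-e}z;q)_e=p''z^e(-v^{1-e}/z;q)_e$. So in all cases $\widetilde g_\delta=u\,g_\delta$, where
\[
u(z)=z^{\max(e,0)}\frac{(-v^{1+|e|}z;q)_\infty}{(-v^{1+|e|}/z;q)_\infty}\in\ZZ[z^{\pm1}][[v]].
\]
On each line, therefore, the coefficients of $\widetilde S$ tend to $0$ and are no larger than the largest coefficient of $S$. This gives $\widetilde S_\delta\to0$. The lines through $\delta$ and $\delta+\phi$ have the same $u$, and $u(z)u(1/z)=1$. Hence the constant term of $g_{\delta+\phi}(z)g_\delta(1/z)$ is unchanged. Summing over the lines finishes the proof.
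\end{proof}

So, in the simply-laced case, our evaluations hold for every quiver in the mutation class. This includes the square product of the Dynkin diagram with $\mathrm A_{k-1}$, which is the form often used in the physics literature.

\begin{thebibliography}{99}
\bibitem{BKRS} K. Baker, S. Kanade, M. C. Russell and C. Sadowski, \emph{Principal subspaces of basic modules for twisted affine Lie algebras, $q$-series multisums, and Nandi's identities}, arXiv preprint, 2022.
\bibitem{Ber} A. Berenstein, \emph{Group-like elements in quantum groups, and Feigin's conjecture}, arXiv:q-alg/9605016.
\bibitem{BS} E. Brieskorn and K. Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972).
\bibitem{BN} M. Buican and T. Nishinaka, \emph{On the superconformal index of Argyres--Douglas theories}, J. Phys. A 49 (2016).
\bibitem{CNV} S. Cecotti, A. Neitzke and C. Vafa, \emph{R-twisting and 4d/2d correspondences}, arXiv:1006.3435.
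\bibitem{CSVY} S. Cecotti, J. Song, C. Vafa and W. Yan, \emph{Superconformal index, BPS monodromy and chiral algebras}, J. High Energy Phys. (2017).
\bibitem{CGS} C. C\'ordova, D. Gaiotto and S.-H. Shao, \emph{Infrared computations of defect Schur indices}, J. High Energy Phys. (2016).
\bibitem{CS} C. C\'ordova and S.-H. Shao, \emph{Schur indices, BPS particles, and Argyres--Douglas theories}, J. High Energy Phys. (2016).
\bibitem{HL} K. Habiro and T. T. Q. L\^e, \emph{Unified quantum invariants for integral homology spheres associated with simple Lie algebras}, Geom. Topol. 20 (2016).
\bibitem{JM} C. Jennings-Shaffer and A. Milas, \emph{Further $q$-series identities and conjectures relating false theta functions and characters}, arXiv preprint, 2020.
\bibitem{KW} V. G. Kac and M. Wakimoto, \emph{A remark on boundary level admissible representations}, C. R. Math. 355 (2017).
\bibitem{Kas} M. Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. 63 (1991).
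\bibitem{Kel} B. Keller, \emph{On cluster theory and quantum dilogarithm identities}, in Representations of Algebras and Related Topics, EMS, 2011.
\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).
\bibitem{Kos1} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).
\bibitem{Kos2} B. Kostant, \emph{On Macdonald's $\eta$-function formula, the Laplacian and generalized exponents}, Adv. Math. 20 (1976).
\bibitem{LW} J. Lepowsky and R. L. Wilson, \emph{The structure of standard modules, I}, Invent. Math. 77 (1984).
\bibitem{Lus} G. Lusztig, \emph{Introduction to Quantum Groups}, Birkh\"auser, 1993.
\bibitem{Mac} I. G. Macdonald, \emph{Affine root systems and Dedekind's $\eta$-function}, Invent. Math. 15 (1972).
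\bibitem{Mil} A. Milas, \emph{Nahm sums and principal subspaces}, arXiv:2612.22160.
\bibitem{Miz} Y. Mizuno, \emph{The three Kanade--Russell identities modulo nine}, arXiv:2609.09653.
\bibitem{SW} L. Shen and D. Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma 9 (2021).
\bibitem{SXY} J. Song, D. Xie and W. Yan, \emph{Vertex operator algebras of Argyres--Douglas theories from M5-branes}, J. High Energy Phys. (2017).
\bibitem{TT} M. Takigiku and S. Tsuchioka, \emph{A proof of conjectured partition identities of Nandi}, Amer. J. Math. 146 (2024).
\bibitem{War} S. O. Warnaar, \emph{The $\mathrm A_2$ Andrews--Gordon identities and cylindric partitions}, arXiv:2111.07550.
\bibitem{Xia} E. X. W. Xia, \emph{The modulo 9 Kanade--Russell identities and their Nahm-sum duals}, arXiv:2609.08816.
\end{thebibliography}

\end{document}
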